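# Manifolds with nef and big tangent bundle are unirational

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Campana–Peternell conjecture predicts that a projective manifold with nef and big tangent bundle is rational homogeneous. We prove, in every dimension, that such a manifold is elliptic in the sense of Gromov. It is therefore unirational and Oka, and the same two conclusions hold for every weak Fano contact manifold. In Picard number one we prove a sharp bound on the dimension of complete subvarieties of the cotangent bundle. We also prove the conjecture itself in Picard number one when the fibres of the Springer map over a minimal leaf are smooth.

## 1. Introduction

We work over ℂ. For a projective manifold Y of dimension n, let ℙ(T\*Y) be the bundle of lines in T\*Y. It is a contact manifold with anticanonical bundle 𝒪(n). The tangent bundle T_Y is called *nef*, or *big*, if 𝒪(1) is.

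### Known results

Druel [Dr] proved that a toric projective contact manifold is a projective space or ℙ(T\*Y), with Y a product of projective lines. In general, a projective contact manifold is either some ℙ(T\*Y) or a Fano manifold of Picard number one [KPSW, De]. Fano contact manifolds were shown in 2026 to be homogeneous [OAI, HLW]; see [Fu] for an account. This settled the LeBrun–Salamon conjecture.

The next class, which contains Druel's examples, is that of contact manifolds with −K nef and big. Classifying them amounts to classifying the manifolds Y with T_Y nef and big. Such a Y is Fano, so it falls under the following conjecture [CP].

**Conjecture (Campana–Peternell).** A Fano manifold with nef tangent bundle is rational homogeneous.

The known cases include:

- T_Y ample [Mo];
- T_Y big and 1-ample [SW];
- dimension at most five (see [Ka] and its references);
- all elementary contractions are ℙ¹-fibrations [OSWW].

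For general Y with T_Y nef and big, it is known that T\*Y is a symplectic resolution [SW] and that the canonical extensions of Y are affine [HP]. To my knowledge, unirationality of Y was not known. The preprint [Wa] states that bigness is automatic for Fano manifolds with nef tangent bundle. We do not use that statement.

### New results

A smooth variety Y is *elliptic* [Gr] if there are an algebraic vector bundle E on Y and a morphism s: E → Y with two properties: s is the identity on the zero section, and each restriction s|E_y is submersive at 0. This is a weak form of homogeneity.

**Theorem A.** *A projective manifold Y with nef and big tangent bundle is elliptic. In particular, Y is unirational, Y is an Oka manifold, and there is a surjective morphism 𝔸ⁿ → Y, where n = dim Y.*

**Corollary.** *Every projective contact manifold with nef and big anticanonical bundle is unirational and Oka.*

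The *pseudoindex* ι of a Fano manifold is the least anticanonical degree of a rational curve on it. The next theorem does not assume bigness.

**Theorem B.** *Let Y be a Fano n-fold of Picard number one with nef tangent bundle. Every complete subvariety of T\*Y disjoint from the zero section has dimension at most n + 1 − ι. If this dimension is attained, then Y carries a nonzero vector field whose general trajectory is dense in a rational curve of degree ι.*

The bound is sharp. A rank one covector on the Grassmannian Gr(k,N) lies on a copy of Gr(k−1,N−2), which has dimension n + 1 − N.

When T_Y is nef and big, consider the *Springer map*

π: T\*Y → X := Spec ⊕_{k≥0} H⁰(Y, SᵏT_Y).

The cone X has finitely many symplectic leaves [Kal]. A *minimal leaf* is a leaf of least dimension in X∖{0}.

**Theorem C.** *Let Y be a projective manifold of Picard number one with nef and big tangent bundle. If the scheme-theoretic fibres of π over some minimal leaf are smooth, then Y is rational homogeneous.*

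This hypothesis holds, for example, for Grassmannians and quadrics. In contrast with [Mo] and [SW], the fibres may have any dimension.

The full Campana–Peternell conjecture is not proved here, and neither is the rationality of Y in Theorem A.

### Method

For Y = G/P with Levi subgroup L, the affine variety G/L is an affine space bundle over both G/P and the opposite flag variety G/P⁻. In §3 we construct this double fibration without a group, using Namikawa's theory of Poisson deformations. In §4 we show that no proper subvariety is a union of fibres of both fibrations. Chains of fibres then give Theorem A.

Theorems B and C use two ideas from the recent classification of Fano contact manifolds [OAI, HLW, Fu]: the two-point tensor of a rational curve, and Hwang's descent theorem. We replace the contact form in those arguments by a complete subvariety of T\*Y.

## 2. Preliminaries

All statements are clear for Y = ℙ¹, so we assume n ≥ 2. Let θ be the tautological 1-form on T\*Y and let ω = dθ. The form ω has weight one for the action of ℂ\* on the fibres.

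Suppose T_Y is nef. Then effective divisors on Y are nef, and Y is Fano if it is rationally connected [DPS]. Recall also that Fano manifolds are simply connected and that nef line bundles on them are semiample.

**Lemma 2.1.** *Let Y be Fano with nef tangent bundle. Let ℳ be a connected component of the stack of nonconstant stable maps of genus zero to Y. Let U → ℳ be the universal curve, with evaluation e: U → Y.*

1. *The map e is smooth, with irreducible fibres.*
2. *Either any two points of Y are joined by a chain of curves of ℳ, or some nonzero effective divisor has degree zero on these curves.*

*Proof.* The pullback of T_Y to a tree of rational curves is globally generated. Hence U is smooth, and e is smooth and proper. The finite part of the Stein factorization of e is étale, so it is trivial. This proves (1).

By [Ko, IV.4.16], there is a proper morphism Y° → T, defined on a dense open subset of Y, whose fibres are the classes for chain equivalence. If T is a point, the first alternative of (2) holds. Otherwise, the closure of the preimage of a divisor of T misses a general curve of ℳ. ∎

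**Lemma 2.2.** *Let T_Y be nef and big.*

1. *Y is Fano, and π is a projective symplectic resolution of the normal cone X.*
2. *The set π⁻¹(0) is the zero section, π is finite on each T\*_yY, and ℂ\* acts freely on X∖{0}.*
3. *Every T\*_yY meets π⁻¹(X_reg).*

*Proof.* The manifold ℙ(T\*Y) is weak Fano, hence rationally connected. So Y is Fano. By the basepoint-free theorem, 𝒪(k) is globally generated for *all* large k, and it defines a birational morphism. This gives (1) and (2).

Suppose (3) fails at y. The fibres of π over singular points have positive dimension, and they are rationally chain connected [HMc]. So every point of T\*_yY lies on a rational curve in T\*Y.

Rational curves form countably many families. We thus obtain a smooth n-fold B and a morphism g: ℙ¹ × B → T\*Y, nonconstant on each ℙ¹, such that g(0,·): B → T\*_yY is dominant. The map π∘g factors through a generically finite map on B. Hence g has generic rank n + 1.

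Every holomorphic form on ℙ¹ × B is pulled back from B, and g\*ω vanishes on {0} × B. Therefore g\*ω = 0. This is impossible, because isotropic subspaces have dimension at most n. ∎

## 3. The opposite fibration

In §§3–4, T_Y is nef and big. Put H = H²(T\*Y, ℂ). We use the following results of Namikawa [Na1, Na2], applied to π.

**Theorem 3.1 (Namikawa).** *There are a flat family 𝔛 → H of affine varieties with central fibre X, and a finite set of rational linear hyperplanes in H, with the following properties.*

1. *The action of ℂ\* extends to a contracting action on 𝔛, of weight one on H.*
2. *The fibres of 𝔛 over the complement of the hyperplanes are smooth.*
3. *Each real chamber 𝔠 is the relative ample cone of an equivariant projective small resolution 𝔛_𝔠 → 𝔛. The variety 𝔛_𝔠 is smooth over H and gives a symplectic resolution of every fibre.*
4. *The ample cone of π is a chamber, and the corresponding central fibre is T\*Y.*

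In (3), the groups H²(𝔛_𝔠) are identified with H through the birational maps between these resolutions. They restrict isomorphically to H² of the central fibres. The 𝔛_𝔠 are the Weyl group twists of the universal Poisson deformations of the symplectic resolutions of X.

**Proposition 3.2.** *Put Y₊ = Y. There exist a projective n-fold Y₋ with nef and big tangent bundle, and vector bundles p_±: V_± → Y_± of rank n + 1, with the following properties.*

1. *Each V_± carries a fibrewise linear function t with kernel T\*Y_±.*
2. *The open set 𝒰 = {t ≠ 0} ∪ π⁻¹(X_reg) of V₊ is identified with an open set of V₋, compatibly with t and with scaling. Its complement has codimension at least two in both V₊ and V₋.*
3. *On Z = {t = 1} we have p₊\*Nef(Y₊) = −p₋\*Nef(Y₋) in H²(Z, ℝ).*

Thus Z is a torsor under T\*Y₊ over Y₊, and also a torsor under T\*Y₋ over Y₋.

*Proof.* Let 𝔠 be the ample cone of π, and choose λ ∈ 𝔠. The hyperplanes are linear, so −𝔠 is also a chamber. Let V_± be the restriction of 𝔛_{±𝔠} to the line ℂλ, and let t be the coordinate on this line. A symplectic resolution is an isomorphism over the smooth locus. This gives the equivariant identification in (2).

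Let π′: X′ → X be the central fibre of V₊ or of V₋. We claim that X′ is a cotangent bundle.

The fixed locus of ℂ\* on X′ lies in the projective variety π′⁻¹(0). The weight of an equivariant ample line bundle changes strictly monotonically between the two ends of an orbit. Hence there is a fixed component F such that no nonconstant orbit tending to F as s → 0 has a limit as s → ∞.

Let F⁺ be the attracting set of F. By the choice of F, the set F⁺∖F misses π′⁻¹(0). So ℂ\* acts freely on it, by Lemma 2.2(2). By the Białynicki-Birula theorem, all positive tangent weights along F are therefore equal to 1.

The symplectic form pairs the weights w and 1 − w. So the only tangent weights are 0 and 1, each with multiplicity n. It follows that dim F = n, that F⁺ is open, and that F⁺ ≅ T\*F equivariantly.

The map F⁺ → X is homogeneous, and only the zero section maps to 0. It is therefore proper. So F⁺ is also closed in X′, which gives X′ = T\*F. The homogeneous functions on X show that 𝒪(1) is semiample on ℙ(T\*F). It is big because π′ is birational. For V₊ we have F = Y. For V₋ we define Y₋ = F.

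Every point of V_± has a limit as s → 0. The fixed locus is Y_±, and all its normal weights are 1. Hence V_± is a vector bundle on which ℂ\* acts by scaling, and t is linear. This proves (1).

Finally, a class is relatively ample on 𝔛_{±𝔠} exactly when it is ample on the fibre Y_± over the vertex. Indeed, relative ampleness is an open condition and the action is contracting. Restricting classes to Z gives (3). ∎

## 4. Proof of Theorem A

Call a closed subset of Z *saturated* if it is both a union of fibres of p₊ and a union of fibres of p₋.

**Proposition 4.1.** *The only nonempty saturated closed subset of Z is Z.*

*Proof.* A saturated closed subset has the form

𝔅 = Z ∩ p₊⁻¹(B₊) = Z ∩ p₋⁻¹(B₋),

with B_± ⊂ Y_± closed. Its irreducible components and its singular locus are again saturated. If the proposition fails, we may therefore assume that B₊ and B₋ are smooth and connected, of the same dimension b < n. Both projections 𝔅 → B_± are homotopy equivalences.

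*Step 1. The normal bundle N of B₊ in Y has numerically trivial determinant.*

We may assume b > 0. Let a be an ample class on Y₊. By Proposition 3.2(3), −a corresponds to an ample class on Y₋.

In H_{2b}(𝔅, ℤ) ≅ ℤ we have [B₋] = ±[B₊]. Both aᵇ·[B₊] and (−a)ᵇ·[B₋] are positive, so

[B₋] = (−1)ᵇ [B₊].

Put ν = c₁(N_{𝔅/Z}). The bundle N_{𝔅/Z} is the pullback of the normal bundle of B₊, and also of that of B₋. These two normal bundles are nef, being quotients of nef bundles. Thus

0 ≤ ν·(−a)^{b−1}·[B₋] = −ν·a^{b−1}·[B₊] ≤ 0.

A nef class of degree zero with respect to a polarization is numerically trivial. This proves Step 1.

*Step 2. Some nef line bundle E on Y is numerically trivial on B₊ but not on Y.*

If b = 0, take E ample. Otherwise B₊ is Fano, by adjunction and Step 1. Choose a rational curve f: ℙ¹ → B₊ that is very free in B₊. Let ℳ be the component of the stack of stable maps to Y that contains f.

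By Lemma 2.1(1), e⁻¹(B₊) is irreducible of dimension −K_Y·f + b − 2. The pointed deformations of f inside B₊ form a family of dimension −K_{B₊}·f + b − 2. By Step 1 these dimensions agree. Hence every curve of ℳ that meets B₊ is contained in B₊.

In particular, chains of these curves do not connect Y. Lemma 2.1(2) gives a nonzero effective divisor E with E·f = 0. This divisor is nef, hence semiample. Deformations of f join two general points of B₊, so the morphism defined by a multiple of E contracts B₊. This proves Step 2.

*Step 3. The contradiction.*

By Proposition 3.2(2), Pic Y₊ = Pic 𝒰 = Pic Y₋. So there is a line bundle E′ on Y₋ together with a trivialization of p₊\*E ⊗ p₋\*E′ on 𝒰. By Proposition 3.2(3), E′ is nef. It is numerically trivial on B₋, because H²(B₊) = H²(𝔅) = H²(B₋). After passing to multiples, we may assume that E and E′ are globally generated.

For sections σ of E and σ′ of E′, the product σσ′ is a regular function on 𝒰. It extends to V₊. The only units on 𝒰 are constants, so the trivialization is a ℂ\*-eigenvector. Consequently, *all the functions σσ′ are homogeneous of one degree δ.*

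Choose σ nowhere zero on B₊ and σ′ nowhere zero on B₋. This is possible because the two bundles are globally generated and numerically trivial there. Then σσ′ is a unit on 𝔅, which is an affine space bundle over a connected projective variety. So σσ′ equals a constant c ≠ 0 on 𝔅. By homogeneity and continuity,

σσ′ = c·t^δ on V₊|_{B₊}.

By Lemma 2.2(3), there is a point ξ ∈ 𝒰 ∩ V₊|_{B₊} with t(ξ) = 0. This point lies in the closure of ℂ\*·𝔅, so p₋(ξ) ∈ B₋. Hence (σσ′)(ξ) ≠ 0, which forces δ = 0.

Functions of degree zero on V₊ are constant. So every product σσ′ is constant, and h⁰(Y,E) = 1. Since E is globally generated, it is trivial. This contradicts Step 2. ∎

**Proof of Theorem A.** Given signs ε₁, ε₂, …, define the space of chains

C_j = {(q₀, …, q_j) ∈ Z^{j+1} : p_{ε_i}(q_{i−1}) = p_{ε_i}(q_i) for 1 ≤ i ≤ j}.

The projection C_j → C_{j−1} is a torsor under a vector bundle, and it has the section q_j = q_{j−1}. So it is a vector bundle of rank n. Let C_j(q) be the fibre of C_j over q₀ = q.

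Take the first n + 1 signs to alternate. Let Z_j be the closure of the image of the endpoint map C_j(q) → Z. The Z_j are irreducible and increasing, and dim Z₁ = n. Each Z_j is a union of fibres of p_{ε_j}. If Z_j = Z_{j+1}, then Z_j is saturated, so Z_j = Z by Proposition 4.1. Therefore

(4.1)  C_{n+1}(q) → Z is dominant for every q ∈ Z.

Since C_{n+1}(q) is rational, this already proves that Y is unirational.

Take the next n + 1 signs to be the first ones in reverse order. Fix y ∈ Y. Choose an affine neighbourhood Y° of y and a section q: Y° → Z of p₊. By Lindel's theorem [Li], every vector bundle on Y° × 𝔸ᵏ is pulled back from Y°. So, after shrinking Y° around y, we have q\*C_j ≅ Y° × 𝔸^{jn} over Y° for all j ≤ 2n + 2.

By (4.1) and generic smoothness, the endpoint map of C_{n+1}(q(y)) is submersive at some chain. Extend that chain to a section of q\*C_{n+1} over Y°. Following each chain by its reverse gives a section γ of q\*C_{2n+2}. The chain γ(y′) ends at q(y′) for every y′ ∈ Y°.

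Submersivity of the endpoint map is preserved when a chain is lengthened. This follows by base change from the identity C_j(q) = C_{j−1}(q) ×_{Y_{ε_j}} Z. So the endpoint map of C_{2n+2}(q(y)) is submersive at γ(y).

Translate γ to the zero section, and compose the endpoint map with p₊. We obtain a morphism

s: Y° × 𝔸ᴺ → Y,  s(y′,0) = y′,

such that s(y′,·) is submersive at 0 for all y′ near y.

Thus Y has a dominating spray near each of its points. By Gromov's localization lemma and the theorem of Kaliman–Zaidenberg [Gr, KZ], a smooth variety with this property is elliptic. Elliptic manifolds are Oka [Gr]. A compact elliptic n-fold is the image of a morphism from 𝔸ⁿ [Fo1]. ∎

**Proof of the Corollary.** By [KPSW], the manifold is either Fano of Picard number one or of the form ℙ(T\*Y). In the first case it is rational homogeneous [OAI, HLW]. In the second case T_Y is nef and big, so Theorem A applies to Y. Unirationality passes to projectivized vector bundles, and so does the Oka property [Fo2]. ∎

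## 5. Proof of Theorem B

Let Y be Fano of Picard number one with nef tangent bundle. Fix a component ℳ of the space of rational curves of degree ι, and call its members *lines*. We write a line as a map f: ℙ¹ → Y, birational onto its image.

Since ι is minimal, ℳ is a projective manifold and U → ℳ is a ℙ¹-bundle. By Lemma 2.1, e: U → Y is smooth with irreducible fibres of dimension ι − 2. Moreover, any two points of Y are joined by a chain of lines.

For a line f, let P_f ⊂ f\*T_Y be the sum of the summands of positive degree. The quotient f\*T_Y/P_f is trivial, and some summand has degree at least two. Hence

(5.1)  rk P_f ≤ ι − 1, and evaluation at any a ∈ ℙ¹ identifies H⁰(f\*Ω_Y) with the annihilator of P_f(a).

We need two results on the variety of minimal rational tangents 𝒞_y ⊂ ℙ(T_yY) at a general point y. In our situation 𝒞_y is irreducible.

- **Descent** ([Hw], building on [HM]). Suppose 𝒞_y is finite or nonlinear. Let h: Σ → Y be a surjective morphism from a projective variety. Then every section of h\*T_Y is the pullback of a vector field on Y.
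- **The linear case** ([Ar]). If 𝒞_y is a linear subspace, then a dense open subset of Y is a projective space bundle. In Picard number one this forces Y ≅ ℙⁿ.

Theorem B follows from the next statement.

**Proposition 5.1.** *Let S ⊂ T\*Y be an irreducible complete subvariety disjoint from the zero section, of the largest possible dimension s. Then s ≤ n + 1 − ι.*

*If equality holds, there is a vector field v_S on Y with the following property. Let f be a line and a ∈ ℙ¹, and suppose that ξ ∈ S lies over f(a) with ⟨ξ, f′(a)⟩ ≠ 0. Then f(ℙ¹∖{a}) is a trajectory of v_S. Such trajectories cover a dense subset of Y.*

*Proof.* The projection S → Y is proper and affine, hence finite. Put

Σ₁ = S ×_Y U,  Σ₂ = Σ₁ ×_ℳ U.

These are irreducible projective varieties, and dim Σ₂ = s + ι − 1. Write their points as (ξ,f,a) and (ξ,f,a,b). Define h: Σ₂ → Y by h(ξ,f,a,b) = f(b).

*Step 1. The pairing ⟨ξ, f′(a)⟩ is not identically zero on Σ₁.*

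Suppose it is. Fix ξ, and differentiate along the deformations of f that fix f(a). These deformations are unobstructed. We find that ξ annihilates w′(a) for every section w of f\*T_Y vanishing at a. Such derivatives span P_f(a). By (5.1), ξ therefore extends uniquely to a section of f\*Ω_Y, and this section vanishes nowhere.

Evaluation at a is linear and injective on H⁰(f\*Ω_Y) for every pointed line. So it embeds the space of pointed lines equipped with such a section as a closed subscheme of U ×_Y T\*Y. The extensions thus define a morphism Σ₂ → T\*Y. Its image is irreducible and complete, misses the zero section, and contains S. By maximality, this image is S.

It follows that the image of S in Y contains every line that it meets. Hence S → Y is surjective. Choose a rational curve in Y on which T_Y is ample, and a curve in S dominating it. On the normalization of the latter curve, the dual of an ample bundle has a nonzero section. This is impossible.

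*Step 2. The map h is generically finite.*

The tensor (a − b)² ∂_a ⊗ ∂_b on ℙ¹ × ℙ¹ is regular and invariant under PGL₂. Hence the formula

(5.2)  v(ξ,f,a,b) = (a − b)² ⟨ξ, f′(a)⟩ f′(b)

defines a section v of h\*T_Y. It is nonzero by Step 1.

Suppose h is not generically finite. Then h contracts an irreducible complete curve Φ through a point where v ≠ 0. Let y = h(Φ). The map v: Φ → T_yY is constant and nonzero. So along Φ the derivative f′(b) is nonzero and has a fixed direction. In other words, the tangent line of the curve at b forms a trivial line bundle on Φ.

Suppose first that the line f varies along Φ. Then the ruled surface over the normalization of Φ maps generically finitely to Y and contracts the section b. By the Hodge index theorem, this section has negative self-intersection. But we have just seen that its normal bundle is trivial.

So f is constant along Φ, and hence so is b. Since S → Y is finite, a must vary. It then takes the value b somewhere, and at that point v = 0. This is again a contradiction.

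Thus h is generically finite, and s + ι − 1 ≤ n.

*Step 3. The case of equality.*

If s + ι − 1 = n, then h is surjective. If Y ≇ ℙⁿ, descent gives a vector field v_S with v = h\*v_S. If Y ≅ ℙⁿ, then S is a point and h is birational, so the same conclusion holds.

When ⟨ξ, f′(a)⟩ ≠ 0, formula (5.2) says that v_S is f-related to a nonzero vector field on ℙ¹ with a double zero at a. The flow of that field is transitive on ℙ¹∖{a}. The resulting trajectories cover a dense subset of Y, by Step 1 and the surjectivity of h. ∎

## 6. Proof of Theorem C

Let O be a minimal leaf over which the fibres of π are smooth. By [Kal, Theorem 2.3], O is a smooth symplectic variety, and it is a closed Poisson subvariety of X∖{0}. It is stable under ℂ\*. Write dim O = 2r, where r ≥ 1. Let M = π⁻¹(O), with its scheme structure.

**Lemma 6.1.** *The map M → O is smooth, with connected fibres of dimension n − r. We have (T_M)^⊥ = T_{M/O} and ω|_M = π\*ω_O. The projection M → Y is flat and surjective. Its fibres M_y ⊂ T\*_yY∖{0} are closed cones of pure dimension r.*

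*Proof.* The Hamiltonian vector fields of functions pulled back from X preserve M. Their images span the tangent spaces of O. Their flows therefore identify M locally with the product of an open subset of O and a fibre. So M and M → O are smooth. The fibres are connected because X is normal.

At a point of M, let K = ker dπ, which is the tangent space to the fibre. The restriction of θ to this smooth projective fibre is a holomorphic 1-form, hence closed. Therefore K ⊂ K^⊥.

The space K^⊥ is spanned by the Hamiltonian vectors above. So it is contained in T_M and maps onto T_O. Since it also contains K, it equals T_M. This gives dim K = n − r and dim M = n + r. The identity ω|_M = π\*ω_O holds on Hamiltonian vectors because π is a Poisson map, so it holds everywhere.

Each M_y is isotropic and finite over O. Hence dim M_y ≤ r = dim M − n. So M → Y is an equidimensional morphism of smooth varieties, and it is flat. Its image is open by flatness, and closed because M/ℂ\* is projective. ∎

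Call a pointed line (f,a) *good* if ⟨ξ, f′(a)⟩ ≠ 0 for some ξ ∈ M_{f(a)}.

**Lemma 6.2.** *For every line f, the pointed line (f,a) is good for all but finitely many a.*

*Proof.* By flatness, goodness is an open condition on a. Suppose that no a is good. Then θ pulls back to zero on the smooth locus of the reduced variety R = (ℙ¹ ×_Y M)_red.

By Lemma 6.1, the image of R in O is then isotropic, so it has dimension at most r. All the r-dimensional cones π(M_{f(a)}) are thus unions of components of one fixed variety.

The flat family M/ℂ\* → Y defines a morphism

Y → Chow(O/ℂ\*),  y ↦ π_\*[M_y/ℂ\*].

We have just seen that it contracts f. Since Y has Picard number one, it is constant. This is absurd, because the cones π(M_y) have dimension r and cover O, which has dimension 2r. ∎

**Lemma 6.3.** *We have r ≤ ι − 1.*

*Proof.* Choose a good pointed line (f,a), and put y = f(a). Consider the restriction map

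ρ: M_y → P_f(a)\*.

Choose ξ ∈ M_y with ⟨ξ, f′(a)⟩ ≠ 0. We show that the fibre of ρ through ξ is finite. By (5.1), this proves the lemma.

This fibre is closed in T\*_yY, because it lies in an affine subspace that does not contain 0. If it is infinite, it contains an unbounded curve. A branch at infinity has the form ξ + τ⁻ᵏη(τ). Here k ≥ 1, the germ η is holomorphic with values in the annihilator of P_f(a), and η(0) ≠ 0. Since M_y is a closed cone in T\*_yY∖{0}, we get

(6.1)  η(τ) + τᵏξ ∈ M_y for all small τ, including τ = 0.

By (5.1), η(τ) extends to a section of f\*Ω_Y. These sections form a holomorphic family of curves g_τ: ℙ¹ → T\*Y with g_τ(a) = η(τ). Since X is affine, each π∘g_τ is constant.

Let φ be a function on X that vanishes on O. By (6.1),

φ∘π∘g_τ = φ(π(η(τ))) = O(τᵏ).

The functions φ∘π generate the ideal of M. Hence ψ∘g_τ = O(τᵏ) for every local equation ψ of M. In particular, g₀ lies in a fibre of M → O.

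Taking the coefficient of τᵏ in ψ∘g_τ defines a global section ν of g₀\*N, where N is the normal bundle of M in T\*Y. By (6.1), ν(a) is the class of the vertical tangent vector −ξ.

By Lemma 6.1, the tangent vectors of g₀ lie in (T_M)^⊥. So ω(ν, dg₀) is a well-defined holomorphic 1-form on ℙ¹, and it must vanish. But its value at a is ±⟨ξ, f′(a)⟩ ≠ 0. This contradiction proves the lemma. ∎

**Proof of Theorem C.** By Lemmas 6.1 and 6.3, each fibre S of M → O is an irreducible complete variety of dimension

n − r ≥ n + 1 − ι.

By Proposition 5.1 equality holds, and each such S gives a vector field v_S on Y.

Let Y₀ ⊂ Y be a closed orbit of Aut⁰(Y). Let f be a line with f(b) ∈ Y₀ for some b. By Lemma 6.2, there are a ≠ b and ξ ∈ M_{f(a)} with ⟨ξ, f′(a)⟩ ≠ 0. Let S be the fibre of M → O through ξ.

By Proposition 5.1, f(ℙ¹∖{a}) is the trajectory of v_S through f(b). It therefore lies in Y₀. So Y₀ contains every line that it meets. Since chains of lines connect Y, we conclude that Y₀ = Y. Thus Y is a homogeneous Fano manifold, hence rational homogeneous. ∎

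## References

[Ar] C. Araujo, *Rational curves of minimal degree and characterizations of projective spaces*, Math. Ann. 335 (2006).

[CP] F. Campana, T. Peternell, *Projective manifolds whose tangent bundles are numerically effective*, Math. Ann. 289 (1991).

[De] J.-P. Demailly, *On the Frobenius integrability of certain holomorphic p-forms*, in Complex Geometry (Göttingen, 2000), Springer, 2002.

[DPS] J.-P. Demailly, T. Peternell, M. Schneider, *Compact complex manifolds with numerically effective tangent bundles*, J. Algebraic Geom. 3 (1994).

[Dr] S. Druel, *Structures de contact sur les variétés toriques*, arXiv, July 1998.

[Fo1] F. Forstnerič, *Surjective holomorphic maps onto Oka manifolds*, in Complex and Symplectic Geometry, Springer INdAM Ser. 21, 2017.

[Fo2] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.

[Fu] B. Fu, *The classification of Fano contact manifolds revisited*, arXiv:2611.01423.

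[Gr] M. Gromov, *Oka's principle for holomorphic sections of elliptic bundles*, J. Amer. Math. Soc. 2 (1989).

[HLW] Hu, Liu, Wan, *Transverse rational curves and the homogeneity of contact Fano manifolds*, arXiv:2610.38736; see also arXiv:2610.10410.

[HM] J.-M. Hwang, N. Mok, *Birationality of the tangent map for minimal rational curves*, Asian J. Math. 8 (2004).

[HMc] C. Hacon, J. McKernan, *On Shokurov's rational connectedness conjecture*, Duke Math. J. 138 (2007).

[HP] A. Höring, T. Peternell, *Stein complements in compact Kähler manifolds*, Math. Ann. (2024).

[Hw] J.-M. Hwang, *Deformation of holomorphic maps onto Fano manifolds of second and fourth Betti numbers 1*, Ann. Inst. Fourier 57 (2007).

[Ka] A. Kanemitsu, *Fano 5-folds with nef tangent bundles*, Math. Res. Lett. 24 (2017).

[Kal] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. Reine Angew. Math. 600 (2006).

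[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[KPSW] S. Kebekus, T. Peternell, A. Sommese, J. Wiśniewski, *Projective contact manifolds*, Invent. Math. 142 (2000).

[KZ] S. Kaliman, M. Zaidenberg, *Gromov ellipticity and subellipticity*, Forum Math. 36 (2024).

[Li] H. Lindel, *On the Bass–Quillen conjecture concerning projective modules over polynomial rings*, Invent. Math. 65 (1981).

[Mo] S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. 110 (1979).

[Na1] Y. Namikawa, *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011); part II, Kyoto J. Math. 50 (2010).

[Na2] Y. Namikawa, *Poisson deformations and birational geometry*, J. Math. Sci. Univ. Tokyo 22 (2015).

[OAI] OpenAI, *Contact Fano manifolds and the LeBrun–Salamon conjecture*, manuscript, September 2026.

[OSWW] G. Occhetta, L. Solá Conde, K. Watanabe, J. Wiśniewski, *Fano manifolds whose elementary contractions are smooth ℙ¹-fibrations*, Ann. Sc. Norm. Super. Pisa 17 (2017).

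[SW] L. Solá Conde, J. Wiśniewski, *On manifolds whose tangent bundle is big and 1-ample*, Proc. London Math. Soc. 89 (2004).

[Wa] J. Wang, *An abundance-type result for the tangent bundles of smooth Fano varieties*, arXiv:2408.03799.
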